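\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{theoremi}{Theorem}
\newtheorem{corollaryi}[theoremi]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{Almost Lipschitz equivalence of $L_p$ and $\ell_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We consider homeomorphisms which, together with their inverses, are H\"older of every order less than one on bounded sets. We prove that such a homeomorphism between $L_p$ and $\ell_p$ exists exactly when $p\le 2$. It follows that, for $1\le p<2$, all non-Hilbertian complemented subspaces of $L_p$ are equivalent in this sense. We then obtain the sharp quantitative form of the theorems of Enflo and Bourgain: at distances larger than one, the ball of radius $R$ of $L_p$ embeds into $\ell_p$ with optimal distortion of order $\log R$ if $p=1$, and $(\log R)^{1/p-1/2}$ if $1<p<2$. Finally, we show that every proper snowflake of $L_p$, $1\le p\le 2$, Lipschitz embeds into $\ell_p$.
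\end{abstract}

\section{Introduction}

Much of the nonlinear theory of Banach spaces asks how poor an equivalence may be before the linear structure is lost. The classical test for this question is the pair formed by $L_p=L_p[0,1]$ and $\ell_p$, with $p\ne2$. These spaces have the same finite dimensional structure, so only infinite dimensional arguments can separate them. They are not uniformly homeomorphic, as was shown by P. Enflo for $p=1$, by J. Bourgain for $1<p<2$, and by E. Gorelik for $p>2$ (see \cite[Chapter 10]{BL}, \cite{Bourgain} and \cite{Gorelik}). W. Johnson, J. Lindenstrauss and G. Schechtman then proved that $\ell_p$, $1<p<\infty$, is determined by its uniform structure \cite{JLS}. More recently, B. Braga and G. Lancien showed that, for $p\ge2$, it is determined even by coarse Lipschitz maps which invert each other only up to a sublinear error \cite[Theorem 1]{BragaLancien}. They also observed that the midpoint argument, on which the range $p<2$ depends, is much more fragile than the arguments for $p>2$ \cite[Remark 4.4]{BragaLancien}.

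In all these results the maps are Lipschitz for large distances. This paper examines what happens when it is the Lipschitz condition that is relaxed. Some relaxation certainly destroys rigidity: the Mazur maps \cite{Mazur}, composed through Hilbert space, give a bijection $L_p\to\ell_p$ which is H\"older on bounded sets in both directions, with exponent $\min\{p/2,2/p\}$. We show that, for $p<2$, an arbitrarily small loss in the exponent is already enough.

\begin{definition}
A map between metric spaces is \emph{almost Lipschitz} if, for every $\alpha\in(0,1)$, it is $\alpha$-H\"older on every bounded set. Metric spaces $X$ and $Y$ are \emph{almost Lipschitz equivalent}, written $X\approx Y$, if there is a bijection $f:X\to Y$ such that $f$ and $f^{-1}$ are almost Lipschitz.\footnote{The H\"older constants may depend on $\alpha$ and on the bounded set. The words ``almost Lipschitz'' have a different meaning in \cite{BaudierLancien}.}
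\end{definition}

The following is our main result.

\begin{theoremi}[Proved in Subsection \ref{SubMain} below]\label{ThmMain}
Let $p\in[1,\infty)$. Then $L_p\approx\ell_p$ if and only if $p\le2$. For $p=1$, the equivalence and its inverse can be chosen with modulus of continuity $O(t\log(1/t))$ on bounded sets.
\end{theoremi}

For $p\in(1,\infty)\setminus\{2\}$, there are uncountably many isomorphism classes of complemented subspaces of $L_p$ \cite{BRS}. Below $2$, almost Lipschitz maps can only tell whether such a subspace is Hilbertian. Above $2$, they still recognize $\ell_p$.

\begin{corollaryi}[Proved in Subsection \ref{SubAppl} below]\label{CorComplemented}
Let $X$ be an infinite dimensional complemented subspace of $L_p$. If $p\in[1,2)$ and $X$ is not isomorphic to $\ell_2$, then $X\approx\ell_p$. If $p\in(2,\infty)$ and $X\approx\ell_p$, then $X$ is isomorphic to $\ell_p$.
\end{corollaryi}

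Next, we measure exactly how much the theorems of Enflo and Bourgain forbid. For $R\ge2$, let $D_p(R)$ be the infimum of all $D$ for which some map $f:RB_{L_p}\to\ell_p$ satisfies
\begin{equation}\label{EqDist}
\|x-y\|\le\|f(x)-f(y)\|\le D\|x-y\|\ \text{ whenever }\ \|x-y\|\ge1.
\end{equation}
A coarse Lipschitz embedding of $L_p$ into $\ell_p$ would make $D_p$ bounded. Put
\[\gamma=1\ \text{ if } p=1,\qquad \gamma=\frac1p-\frac12\ \text{ if } 1<p<2.\]

\begin{theoremi}[Proved in Section \ref{SecDist} below]\label{ThmDist}
If $p\in[1,2)$, then $D_p(R)$ is equivalent to $(\log R)^{\gamma}$, with constants depending only on $p$. If $p>2$, then $D_p(R)\ge c_pR^{1-2/p}$ for some $c_p>0$.
\end{theoremi}

\begin{corollaryi}[Proved in Subsection \ref{SubAppl} below]\label{CorSnow}
Let $p\in[1,2]$ and $\theta\in(0,1)$. Then $(L_p,\|x-y\|^\theta)$ Lipschitz embeds into $\ell_p$. In particular, the $\ell_p$-compression exponent of $L_p$ is $1$.
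\end{corollaryi}

For $p<2$, the $\ell_p$-compression exponent of $\ell_2$ is known to be $1$ (see F. Baudier \cite{Baudier}), and passing through $\ell_2$ gives the lower bound $p/2$ for that of $L_p$. We know of no better earlier bound. For proper subsets of $L_p$, where finite dimensional arguments suffice, see \cite{BaudierLancien}. The new part of Theorem \ref{ThmDist} is the upper bound. The lower bounds are quantitative forms of the midpoint argument (compare \cite{Diamonds}) and of the graph argument of N. Kalton and L. Randrianarivony \cite{KR}.

We end this introduction with a word on the proofs. A function in $L_p$ is close to one of its dyadic conditional expectations, and these lie in copies of $\ell_p^n$. The right conditional expectation cannot be selected continuously, so we select a probability distribution on the dyadic levels instead. Averaging finite rank approximations with weights that depend on the point is an idea of Kalton \cite{Kalton}, who used it to build uniformly continuous sections of quotient maps. In Section \ref{SecDecomp} we find weights which lose only a logarithm. For $p=1$ this gives a section of a linear quotient map $\ell_1\to L_1$, and the method of I. Aharoni and Lindenstrauss \cite{AL} finishes the proof. For $1<p<2$ there is no linear quotient map $\ell_p\to L_p$. In Section \ref{SecEquiv} we therefore construct a nonlinear one, together with homeomorphisms which play the role of translations.

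\section{Preliminaries}

\subsection{Notation and basic properties}
All spaces are real. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $p$, and $A\asymp B$ if $A\lesssim B\lesssim A$. We write $a\vee b$ and $a\wedge b$ for maxima and minima. Almost Lipschitz maps are bounded on bounded sets and are stable under composition and finite products. So $\approx$ is an equivalence relation compatible with finite products.

Let $P_0=0$. For $n\ge1$, let $P_n$ be the conditional expectation with respect to the dyadic intervals of length $2^{1-n}$, and let $d_n=P_n-P_{n-1}$. The space $P_nL_p$ is isometric to $\ell_p^{2^{n-1}}$. We use the following standard martingale inequalities (see \cite{AK} and \cite{Burkholder}). For $1<p<\infty$,
\begin{equation}\label{EqSquare}
\|x-P_nx\|\asymp\Big\|\Big(\sum_{m>n}(d_mx)^2\Big)^{1/2}\Big\|.
\end{equation}
For $r\ge2$ and any choice of signs, $\sum\pm d_n$ has norm at most $r-1$ on $L_r$. Finally, let $1\le p<2$, $0=n_0\le n_1\le\dots\le n_k$ and $h_j=(P_{n_j}-P_{n_{j-1}})h$. Then
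\begin{equation}\label{EqBlocks}
\Big\|\sum_{j=1}^kh_j\Big\|\lesssim\Big(\sum_{j=1}^k\|h_j\|^p\Big)^{1/p}\lesssim k^\gamma\|h\|.
\end{equation}
This is trivial for $p=1$. For $p>1$ it follows from unconditionality, type $p$, cotype $2$ and H\"older's inequality.

\subsection{Tails and windows}
If $v=(v_n)_{n\ge1}$ belongs to $\ell_r$, or to an $\ell_r$-sum of normed spaces, we put
\[\tau_n(v)=\Big(\sum_{m\ge n}\|v_m\|^r\Big)^{1/r}.\]

\begin{lemma}\label{LemHardy}
Let $1<r<\infty$ and $v,h\in\ell_r$. Let $\dot\tau_n$ be the derivative of $\tau_n(v+sh)$ at $s=0$ and, for $j\in\Z$, let
\[H_j=\sup\{|\dot\tau_n| : 2^{-j-1}\le\tau_n(v)\le2^{-j}\},\qquad \sup\emptyset=0.\]
Then $\|(H_j)_j\|_r\le C_r\|h\|_r$.
\end{lemma}

\begin{proof}
Let $W_i=\{m:2^{-i-1}<\tau_m(v)\le2^{-i}\}$, so that $\|v1_{W_i}\|_r\le2^{-i}$. We have $|\dot\tau_n|\le\tau_n(v)^{1-r}\sum_{m\ge n}|v_m|^{r-1}|h_m|$. H\"older's inequality on each $W_i$ gives
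\[H_j\le2^{r-1}\sum_{i\ge j}2^{-(i-j)(r-1)}\|h1_{W_i}\|_r.\]
The $W_i$ are disjoint, so Young's inequality gives the result.
\end{proof}

The next lemma selects, in a Lipschitz way, a random place where the tail of a sequence crosses a given height. We let $\ell_p^+$ be the positive cone of $\ell_p$, and for $c\in\ell_p^+$ we set $c_0=\tau_0(c)=\infty$.

\begin{lemma}\label{LemWindow}
Let $1\le p<\infty$. For $j\ge1$ and $c\in\ell_p^+$, there is a nonnegative sequence $w^j(c)=(w^j_n(c))_{n\ge0}$ of $\ell_p$-norm one, with the following properties.
\begin{enumerate}
\item If $w_n^j(c)\ne0$, then $\tau_{n+1}(c)<2^{-j}$ and $\tau_n(c)>2^{-j-1}$.
\item If $p>1$, then $\sum_{j\ge1}\big(2^{-j}\|w^j(c)-w^j(c')\|\big)^p\lesssim\|c-c'\|^p$.
\item If $p=1$, then, for all $k\geq 1$,
\[\sum_{j=1}^k2^{-j}\|w^j(c)-w^j(c')\|\lesssim\|c-c'\|+k\sup_{n\ge1}|\tau_n(c)-\tau_n(c')|.\]
\end{enumerate}
\end{lemma}

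\begin{proof}
Let $\psi$ be $0$ on $[0,1/2]$, $1$ on $[2/3,\infty]$ and affine in between. Let $\chi$ be $1$ on $[0,3/4]$, $0$ on $[1,\infty)$ and affine in between. With $t=2^{-j}$ and $\tau_n=\tau_n(c)$, put
\[b^j_n(c)=(c_n\wedge t)\,\psi(\tau_n/t)\,\chi(\tau_{n+1}/t).\]
Let $n_1$ be the first $n$ with $\tau_{n+1}\le3t/4$, and $n_2$ the last $n$ with $\tau_n\ge2t/3$. Both cutoffs equal $1$ on $[n_1,n_2]$, and $\|c1_{[n_1,n_2]}\|\ge\tau_{n_1}-\tau_{n_2+1}\ge t/12$. Hence $\|b^j(c)\|\ge t/12$. Define $w^j(c)=b^j(c)/\|b^j(c)\|$. Then (1) holds, and
\[2^{-j}\|w^j(c)-w^j(c')\|\le24\,\|b^j(c)-b^j(c')\|.\]

Let $[s]_j$ be the point of $[t/2,t]$ nearest to $s$, and let $\Delta_j=\sup_{n\geq 1}|[\tau_n(c)]_j-[\tau_n(c')]_j|$. For $n$ in the support $N_j$ of $b^j(c)$,
\[|b_n^j(c)-b_n^j(c')|\le|c_n\wedge t-c_n'\wedge t|+10\,(c_n\wedge t)\,\Delta_j/t.\]
As $\sum_{n\in N_j}(c_n\wedge t)^p\le2t^p$, the last terms have $\ell_p(N_j)$-norm $\lesssim\Delta_j$.

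We now fix $n\geq 1$ and sum the $p$-th powers of the first terms over the $j$ with $n\in N_j$. If $c_n\le t$, then $t/2<\tau_n<2t$, which happens for at most two values of $j$. If $c_n>t$, the term equals $(t-c_n')_+$, which is at most $|c_n-c_n'|$ and at least halves when $t$ is halved. So this sum is $\lesssim|c_n-c'_n|^p$. For $n=0$ the first terms vanish. Exchanging the roles of $c$ and $c'$, we conclude that
\[\sum_{j\le k}\|b^j(c)-b^j(c')\|^p\lesssim\|c-c'\|^p+\sum_{j\le k}\Delta_j^p.\]
This proves (3). If $p>1$, differentiate along the segment from $c$ to $c'$. Lemma \ref{LemHardy} and Minkowski's inequality give $\|(\Delta_j)_j\|_p\lesssim\|c-c'\|$, and (2) follows.
\end{proof}

\section{Decomposing a function into finite dimensional pieces}\label{SecDecomp}

We first attach to each $x\in L_p$ an element of $\ell_p^+$ whose tails control $\|x-P_nx\|$. The constructions for $p>1$ and $p=1$ are different.

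\begin{lemma}\label{LemControlp}
Let $1<p<2$ and $k\ge1$. There is a map $c:B_{L_p}\to\ell_p^+$ with Lipschitz constant $\lesssim k^\gamma$ such that
\[\|x-P_nx\|\lesssim\tau_{n+1}(c(x))+2^{-k}\ \text{ for all }\ n\ge0.\]
\end{lemma}

\begin{proof}
Let $\phi$ be $0$ on $[0,1]$, $1$ on $[2,\infty)$ and affine in between. For $v\in\ell_2$, with $\ell_2$-tails $\tau_n=\tau_n(v)$, put
\[\Gamma_n(v)=|v_n|^{2/p}\,\tau_n^{1-2/p}\,\phi(2^k\tau_n/\tau_1),\]
and $\Gamma_n(v)=0$ if $\tau_n=0$. Since $p<2$,
\begin{equation}\label{EqTele}
\tfrac p2\,v_n^2\tau_n^{p-2}\le\tau_n^p-\tau_{n+1}^p\le v_n^2\tau_n^{p-2}.
\end{equation}
Telescoping up to the first index at which the tail is below $2^{1-k}\tau_1$ gives
\begin{equation}\label{EqDom}
\tau_n^p\le\sum_{m\ge n}\Gamma_m(v)^p+(2^{1-k}\tau_1)^p.
\end{equation}

We claim that $\Gamma:\ell_2\to\ell_p$ has Lipschitz constant $\lesssim k^\gamma$. Each $\Gamma_n$ is absolutely continuous on segments, so it suffices to bound the derivative in a direction $h$. Put $u_n=|v_n|/\tau_n$. Only the indices with $\tau_n\ge2^{-k}\tau_1$ matter, and for them
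\[|\dot\Gamma_n|\lesssim u_n^{2/p-1}|h_n|+u_n^{2/p}|\dot\tau_n|+u_n^{2/p}\tau_n|\dot\tau_1|/\tau_1.\]
These indices lie in at most $k+2$ of the sets $W_j=\{n:2^{-j-1}<\tau_n\le2^{-j}\}$, and $\sum_{n\in W_j}u_n^2\le4$. By H\"older's inequality and Lemma \ref{LemHardy} with $r=2$,
\[\sum u_n^{2-p}|h_n|^p\lesssim k^{1-p/2}\|h\|_2^p
\quad\text{and}\quad
\sum u_n^2|\dot\tau_n|^p\le4\sum H_j^p\lesssim k^{1-p/2}\|h\|_2^p,\]
where $j$ runs over the $k+2$ relevant values. By \eqref{EqTele}, the third terms have $\ell_p$-norm $\lesssim|\dot\tau_1|\le\|h\|_2$. As $1-p/2=p\gamma$, the claim follows.

Let $c_n(x)$ be the $L_p$-norm of the function $s\mapsto\Gamma_n((d_mx(s))_m)$. Integrating the claim and \eqref{EqDom} over $[0,1]$, and using \eqref{EqSquare}, we obtain the lemma.
\end{proof}

\begin{lemma}\label{LemControl1}
There is a map $c:B_{L_1}\to\ell_1^+$ such that, for all $n\ge0$, all $k\ge1$ and all $x,y\in B_{L_1}$,
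\begin{gather*}
\|x-P_nx\|\le2\tau_{n+1}(c(x)),\qquad |\tau_{n+1}(c(x))-\tau_{n+1}(c(y))|\le\|x-y\|,\\
\|c(x)-c(y)\|\lesssim k\|x-y\|+2^{-k}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $A_s=\{x>s\}$ for $s>0$ and $A_s=\{x<s\}$ for $s<0$. Define $B_s$ in the same way from $y$. Then $x=\int\operatorname{sign}(s)1_{A_s}\,ds$, $\int|A_s|\,ds=\|x\|$ and $\int|A_s\triangle B_s|\,ds=\|x-y\|$. Put
\[c_n(x)=\int_{\mathbb R}\|d_n1_{A_s}\|_2^2\,ds.\]
We have $\tau_1(c(x))=\|x\|$. For $n\ge1$ and any set $A$, $\|1_A-P_n1_A\|_2^2=\frac12\|1_A-P_n1_A\|_1$. So
\[\tau_{n+1}(c(x))=\frac12\int\|1_{A_s}-P_n1_{A_s}\|_1\,ds,\]
and the first two estimates follow.

Given sets $A,B$ and $r\ge2$, a suitable choice of signs gives
\[\sum_n\big|\|d_n1_A\|_2^2-\|d_n1_B\|_2^2\big|=\Big\langle\sum_n\pm d_n(1_A+1_B),1_A-1_B\Big\rangle\le2r|A\cup B|^{1/r}|A\triangle B|^{1-1/r}.\]
Let $\delta=\|x-y\|$. Integrating in $s$ and applying H\"older's inequality, we get $\|c(x)-c(y)\|\le2r\delta(2/\delta)^{1/r}$. Take $r=2k$ if $\delta\ge4^{-k}$, and $r=2$ otherwise.
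\end{proof}

Now fix $p\in[1,2)$ and $k\ge1$, and let $c$ be given by the relevant lemma. For $x\in B_{L_p}$, put $a^j(x)=w^j(c(x))$ for $1\le j\le k$, and let $a^0(x)$ be the unit mass at $n=0$. Let
\[I_k=\{(j,m,n):1\le j\le k,\ 0\le m\le n\}.\]
For $r=(j,m,n)\in I_k$, put
\[t_r=2^{-j},\qquad F_r=P_nL_p,\qquad D_r=P_n-P_m,\qquad a_r(x)=a_m^{j-1}(x)\,a_n^j(x).\]
We also put
\[N(x,y)=\Big(\sum_{j=1}^k\big(2^{-j}\|a^j(x)-a^j(y)\|\big)^p\Big)^{1/p}.\]

\begin{proposition}\label{PropDecomp}
There is $C_1\ge1$, depending only on $p$, such that the following hold for all $x,y\in B_{L_p}$ and $h\in L_p$.
\begin{enumerate}
\item If $a_n^j(x)\ne0$, then $\|x-P_nx\|\le C_12^{-j}$. If $a_r(x)\ne0$, then $\|D_rx\|\le3C_1t_r$.
\item For each $j$, $\sum_{m\le n}a_{(j,m,n)}(x)^p=1$. Moreover, $\|x-\sum_ra_r(x)^pD_rx\|\le C_12^{-k}$.
\item $\big(\sum_rt_r^p|a_r(x)-a_r(y)|^p\big)^{1/p}\lesssim N(x,y)$. If $p>1$, then $N(x,y)\lesssim k^\gamma\|x-y\|$. If $p=1$, then $N(x,y)\lesssim k\|x-y\|+2^{-k}$.
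\item $\big(\sum_ra_r(x)^p\|D_rh\|^p\big)^{1/p}\lesssim k^\gamma\|h\|$.
\item For $e\in\{1,p\}$,
\[\big\|a_r(x)^eD_rx-a_r(y)^eD_ry-(a_r(x)\wedge a_r(y))^eD_r(x-y)\big\|\le3C_1t_r|a_r(x)^e-a_r(y)^e|.\]
\end{enumerate}
\end{proposition}

\begin{proof}
Items (1) and (3) follow from Lemmas \ref{LemWindow}, \ref{LemControlp} and \ref{LemControl1}.

Let $n_0=0,n_1,\dots,n_k$ be independent random indices with $\mathbb P(n_j=n)=a_n^j(x)^p$. For $j\ge2$, Lemma \ref{LemWindow}(1) gives $\tau_{n_{j-1}}(c(x))>2^{-j}>\tau_{n_j+1}(c(x))$. Hence $n_0\le n_1\le\dots\le n_k$, and $a_{(j,m,n)}(x)^p=\mathbb P(n_{j-1}=m,\ n_j=n)$. Therefore $\sum_ra_r(x)^pD_rx=\E P_{n_k}x$, which proves (2). Taking expectations in \eqref{EqBlocks} proves (4).

For (5), we may assume that $a_r(x)\ge a_r(y)$. The vector on the left is then $(a_r(x)^e-a_r(y)^e)D_rx$, and (1) applies.
\end{proof}

\section{The distortion of large balls of $L_p$ in $\ell_p$}\label{SecDist}

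The three propositions of this section together give Theorem \ref{ThmDist}.

\begin{proposition}
If $p\in[1,2)$, then $D_p(R)\lesssim(\log R)^\gamma$.
\end{proposition}

\begin{proof}
Choose $k\lesssim\log R$ with $8C_12^{-k}\le1/R$. For $x\in B_{L_p}$, let
\[G(x)=\Big((a_r(x)D_rx)_{r\in I_k},\ (2^{-j}a^j(x))_{j\le k}\Big).\]
This is an element of $(\bigoplus_rF_r)_{\ell_p}\oplus_p\ell_p$, which is isometric to $\ell_p$. Let $x,y\in B_{L_p}$ and $h=x-y$, with $\|h\|\ge1/R$. By Proposition \ref{PropDecomp}(3)--(5), $\|G(x)-G(y)\|\lesssim k^\gamma\|h\|$. After rescaling, it only remains to prove that $\|h\|\lesssim\|G(x)-G(y)\|$.

Choose $i\in\{1,\dots,k\}$ with $\|h\|/(8C_1)<2^{-i}\le\|h\|/(4C_1)$. If $\|a^i(x)-a^i(y)\|\ge1/2$, we are done. Otherwise, let $(n_j)_j$ be the random indices associated with $x$ in the proof of Proposition \ref{PropDecomp}. With probability at least $1/2$, $n_i$ also lies in the support of $a^i(y)$, and then
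\[\|P_{n_i}h\|\ge\|h\|-2C_12^{-i}\ge\|h\|/2.\]
So \eqref{EqBlocks} gives
\[\|h\|^p\lesssim\E\|P_{n_i}h\|^p\lesssim\sum_{t_r\ge2^{-i}}a_r(x)^p\|D_rh\|^p.\]
For these $r$ we have $\|D_rh\|\le2\|h\|\lesssim t_r$. Hence, by Proposition \ref{PropDecomp}(5),
\[a_r(x)\|D_rh\|\lesssim\|a_r(x)D_rx-a_r(y)D_ry\|+t_r|a_r(x)-a_r(y)|.\]
As $N(x,y)\le\|G(x)-G(y)\|$, Proposition \ref{PropDecomp}(3) completes the proof.
\end{proof}

\begin{proposition}
If $p\in[1,2)$, then $D_p(R)\gtrsim(\log R)^\gamma$.
\end{proposition}

\begin{proof}
If $(u_n)_n$ is bounded and $s$-separated in $\ell_p$, and $a,b\in\ell_p$, then
\begin{equation}\label{EqMid}
\limsup_n\big(\|u_n-a\|\vee\|u_n-b\|\big)^p\ge(\|a-b\|/2)^p+s^p/2.
\end{equation}
Indeed, pass to a subsequence converging coordinatewise to some $u$, with $\|u_n-u\|\to\rho$. Then $2\rho^p\ge s^p$, and $\|u_n-v\|^p\to\|u-v\|^p+\rho^p$ for all $v\in\ell_p$.

Let $f$ satisfy \eqref{EqDist}, and call $\|f(x)-f(y)\|/\|x-y\|$ the \emph{stretch} of the pair $(x,y)$.

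Suppose that $p=1$. Consider a pair $(R1_A,R1_B)$ with $A\subset B$, at distance $2\rho\ge2$. Adding to $A$ independent halves of $B\setminus A$, we obtain infinitely many midpoints at mutual distance $\rho$. By \eqref{EqMid}, there is a pair of the same form, at distance $\rho$, whose stretch is larger by at least $1/3$. Starting from $(0,R1_{[0,1]})$, we get $D\ge\lfloor\log_2R\rfloor/3$.

Suppose that $1<p<2$. We work in an isometric copy of $\ell_2$ in $L_p$. Let $\eta=(4D^p)^{-1/(2-p)}\le1$. Consider a pair $(x,y)$ at distance $2\rho$, with stretch $\sigma$ and $\eta\rho\ge1$. Apply \eqref{EqMid} to the images of the points $\frac{x+y}2+\eta\rho e_n$, where $(e_n)_n$ is orthonormal and orthogonal to $x-y$. We obtain a new pair, at distance $\rho\sqrt{1+\eta^2}$, whose stretch $\sigma'\le D$ satisfies $(1+\eta^2)\sigma'^p\ge\sigma^p+\eta^p/2$. Hence
\[\sigma'^p\ge\sigma^p+\eta^p/2-D^p\eta^2=\sigma^p+\eta^p/4.\]
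Start with $0$ and a vector of norm $R/4$. At each step the distance is multiplied by a number in $[1/2,1/\sqrt2]$. So all the points stay in $RB_{L_p}$, and we can perform at least $\log_2(\eta R/8)$ steps. Therefore $\log_2(\eta R/8)\le4D^p\eta^{-p}$, which gives $\log R\lesssim D^{2p/(2-p)}=D^{1/\gamma}$.
\end{proof}

\begin{proposition}\label{PropLarge}
Let $p>2$. Then $D_p(R)\gtrsim R^{1-2/p}$. Moreover, if $f:B_{\ell_2}\to\ell_p$ is $\alpha$-H\"older for some $\alpha\in(2/p,1]$, then $\inf\{\|f(x)-f(y)\|:\|x-y\|\ge1\}=0$.
\end{proposition}

\begin{proof}
Give the $k$-element subsets of $\N$, written as increasing tuples, the Hamming metric. By \cite[Theorem 4.2]{KR}, any $L$-Lipschitz map from this space to $\ell_p$ sends the $k$-element subsets of some infinite set onto a set of diameter $\lesssim Lk^{1/p}$.

For the first statement, apply this to $\bar n\mapsto f(\sum_ie_{n_i})$, where $f$ satisfies \eqref{EqDist}, $(e_n)_n$ is the basis of $\ell_2\subset L_p$ and $k=\lfloor R^2\rfloor$. Comparing two disjoint sets gives $k^{1/2}\lesssim Dk^{1/p}$. For the second, apply it to $\bar n\mapsto f(k^{-1/2}\sum_ie_{n_i})$, whose Lipschitz constant is $O(k^{-\alpha/2})$, and let $k\to\infty$.
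\end{proof}

\section{The almost Lipschitz structure of $L_p$, $p\in[1,2)$}\label{SecEquiv}

\subsection{Translations and the main theorem}\label{SubMain}
Theorem \ref{ThmMain} will be deduced from the following statement.

\begin{theorem}\label{ThmTranslate}
Let $p\in[1,2)$. There are a map $g:\ell_p\to L_p$, Lipschitz on bounded sets, and bijections $\Psi_y:\ell_p\to\ell_p$, for $y\in B_{L_p}$, such that $\Psi_0=\Id$, the maps $(y,z)\mapsto\Psi_y^{\pm1}z$ are almost Lipschitz, and
\[g(\Psi_yz)=g(z)+y\ \text{ for all }\ y\in B_{L_p}\text{ and }z\in\ell_p.\]
\end{theorem}

\begin{proof}[Proof for $p=1$]
In this case $c$ does not depend on $k$, so $a_r(x)$ is defined for all $r\in\bigcup_kI_k$. Identify $\ell_1$ with $(\bigoplus_rF_r)_{\ell_1}$, and let
\[g(z)=\sum_rz_r,\qquad\sigma(x)=(a_r(x)D_rx)_r.\]
Then $g$ is linear and bounded, $\sigma(0)=0$, and $g(\sigma(x))=x$ by Proposition \ref{PropDecomp}(2). The coordinates of $\sigma(x)$ outside $I_k$ have total norm $\lesssim2^{-k}$. So Proposition \ref{PropDecomp}(3)--(5) gives $\|\sigma(x)-\sigma(y)\|\lesssim k\|x-y\|+2^{-k}$ for every $k$. Hence $\sigma$ has modulus of continuity $O(t\log(1/t))$. Take $\Psi_yz=z+\sigma(y)$.
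\end{proof}

The case $p>1$ occupies the next three subsections. We first explain how it is used.

\begin{proof}[Proof of Theorem \ref{ThmMain}]
For $p>2$, apply Proposition \ref{PropLarge} to a copy of $\ell_2$ in $L_p$. The case $p=2$ is trivial. Let $p<2$.

Let $\pi_m$ be the radial retraction of $L_p$ onto $mB_{L_p}$, and let $y^{(m)}=\pi_m(y)-\pi_{m-1}(y)$ for $m\geq 1$. Then $y^{(m)}\in B_{L_p}$ is a Lipschitz function of $y$, it vanishes for $m\ge\|y\|+1$, and $\sum_my^{(m)}=y$. For $y\in L_p$, define
\[\Phi_y=\cdots\circ\Psi_{y^{(2)}}\circ\Psi_{y^{(1)}}.\]
On bounded sets of $y$ this is a finite composition. So the maps $(y,z)\mapsto\Phi_y^{\pm1}z$ are almost Lipschitz, and $g(\Phi_yz)=g(z)+y$. Let $W=g^{-1}(0)$. The map $(y,w)\mapsto\Phi_yw$ is an almost Lipschitz equivalence from $L_p\times W$ onto $\ell_p$, with inverse $z\mapsto(g(z),\Phi_{g(z)}^{-1}z)$. Since $L_p$ is isomorphic to $L_p\oplus L_p$ and to $L_p\oplus\ell_p$,
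\[\ell_p\approx L_p\times W\approx L_p\times L_p\times W\approx L_p\times\ell_p\approx L_p.\]

For $p=1$ we have $\Phi_yz=z+\bar\sigma(y)$, where $\bar\sigma(y)=\sum_m\sigma(y^{(m)})$. Let $J=(J_1,J_2):L_1\to L_1\oplus L_1$ be an isomorphism. The above equivalence $\ell_1\to L_1\oplus\ell_1$ and its inverse are
\begin{align*}
z&\mapsto\big(J_1g(z),\ z-\bar\sigma(g(z))+\bar\sigma(J_2g(z))\big),\\
(y,z)&\mapsto z-\bar\sigma(g(z))+\bar\sigma\big(J^{-1}(y,g(z))\big).
\end{align*}
As $g$ is linear, both have modulus $O(t\log(1/t))$ on bounded sets.
\end{proof}

\subsection{Two elementary constructions}
Until the end of Subsection \ref{SubChain}, we assume that $1<p<2$. The natural replacement for the sum map on $\ell_1$ is $z\mapsto\sum_r\|z_r\|^{p-1}z_r$. Its derivative degenerates at the origin of each coordinate, and it is too large when $z$ is large. The next two lemmas deal with these two defects.

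On a normed space $F$, and for $s\ge0$, consider the bijection
\[\lambda_s(v)=(\|v\|\vee s)^{p-1}v.\]
Fix $\kappa\in(0,1]$. For $a\ge0$ and $b\in B_F$, put
\[\Pi(a,b;v)=\lambda_{\kappa a}^{-1}\big(\lambda_{\kappa a}(v)+a^pb\big).\]
The inverse of $\Pi(a,b;\cdot)$ is $\Pi(a,-b;\cdot)$, and $\Pi(a,b;\cdot)=\Id$ if $a=0$ or $b=0$.

\begin{lemma}\label{LemPush}
Let $u=\Pi(a,b;v)$ and $u'=\Pi(a',b';v')$. Then:
\begin{enumerate}
\item $\|\lambda_0(u)-\lambda_0(v)-a^pb\|\le2\kappa^pa^p$.
\item $\|u-u'\|\lesssim\kappa^{1-p}\big(\|v-v'\|+|a-a'|+(a\vee a')\|b-b'\|\big)$.
\item If $v=v'$, then $\|\lambda_0(u)-\lambda_0(u')\|\lesssim|a^p-a'^p|+\|a^pb-a'^pb'\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that, for $x,y\in F$ and $m=\max\{\|x\|,\|y\|,s\}^{p-1}$,
\begin{equation}\label{EqLam}
\tfrac12m\|x-y\|\le\|\lambda_s(x)-\lambda_s(y)\|\le2m\|x-y\|.
\end{equation}
Assume that $\|x\|\ge\|y\|$ and let $m'=(\|y\|\vee s)^{p-1}$. Then $\lambda_s(x)-\lambda_s(y)=m(x-y)+(m-m')y$. The last vector has norm at most $m(\|x\|-\|y\|)$, because $p\le 2$. It also has norm at most $\|\lambda_s(x)\|-\|\lambda_s(y)\|$. These two bounds give \eqref{EqLam}. Next, if $s\ge s'$, $\|x\|\le s$ and $\rho=\|x\|\vee s'$, then $\|\lambda_s(x)-\lambda_{s'}(x)\|\le(s^{p-1}-\rho^{p-1})\rho$. Hence, for all $x$, $s$ and $s'$,
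\begin{equation}\label{EqLam2}
\|\lambda_s(x)-\lambda_{s'}(x)\|\le|s^p-s'^p|.
\end{equation}
Taking $s'=0$ gives (1).

Assume that $a\ge a'$, and let $s=\kappa a$ and $M=\max\{\|u\|,\|u'\|,s\}$. By \eqref{EqLam} and \eqref{EqLam2},
\[\tfrac12M^{p-1}\|u-u'\|\le\|\lambda_s(v)-\lambda_s(v')\|+\|a^pb-a'^pb'\|+2(a^p-a'^p).\]
Since $\|\lambda_0(u)-\lambda_0(u')\|\le2M^{p-1}\|u-u'\|$, this gives (3). Finally, $a\le M/\kappa$, and $\|v\|^p$ and $\|v'\|^p$ are at most $M^p+a^p$. So the right hand side is
\[\lesssim(M/\kappa)^{p-1}\big(\|v-v'\|+|a-a'|+a\|b-b'\|\big),\]
which gives (2).
\end{proof}

Now let $V$ be a Banach space and $Z=\ell_p(V)$. For $z,h\in Z$, put
\[\|h\|_z=\Big(\sum_i(1\vee\tau_i(z))^{p(p-1)}\|h_i\|^p\Big)^{1/p}\ \text{ and }\ L(z)=\log(e+\|z\|).\]
Notice that $\|h\|\le\|h\|_z$, and that $\|\cdot\|_z$ and $\|\cdot\|_w$ are $2$-equivalent if $\|z-w\|\le1$.

\begin{lemma}\label{LemRescale}
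There is a homeomorphism $\Omega:Z\to Z$ with $\Omega0=0$ and $\|z\|\le\|\Omega z\|$ such that, whenever $\|z-w\|\le1/2$,
\begin{equation}\label{EqOmega}
L(z)^{-1}\|z-w\|_z\lesssim\|\Omega z-\Omega w\|\lesssim L(z)^2\|z-w\|_z.
\end{equation}
Moreover, for such $z$ and $w$,
\begin{equation}\label{EqEnergy}
\sum_i(\|z_i\|\vee\|w_i\|)^{p-1}\|z_i-w_i\|\lesssim L(z)\|z-w\|_z.
\end{equation}
\end{lemma}

\begin{proof}
Write $e_i=\tau_i(z)^p$ and $e_i'=\tau_i(w)^p$, so that $1\vee e_i\asymp1\vee e_i'$. Comparing sums with integrals,
\begin{equation}\label{EqLog}
\sum_i\frac{\|z_i\|^p+\|w_i\|^p}{1\vee e_i}\lesssim\int_0^{e_1\vee e_1'}\frac{du}{1\vee u}\lesssim L(z).
\end{equation}
Then \eqref{EqEnergy} follows from H\"older's inequality.

Let $\varphi(u)=\int_0^u(1\vee s)^{p-1}ds$, and define $\Omega z=(m_i(z)z_i)_i$, where
\[m_i(z)^p=\int_0^1\varphi'\big(e_{i+1}+s(e_i-e_{i+1})\big)\,ds.\]
Then $\tau_i(\Omega z)^p=\varphi(e_i)$. The same formula with $\varphi^{-1}$ in place of $\varphi$ defines $\Omega^{-1}$. Its multipliers are continuous and bounded by $1$, so $\Omega^{-1}$ is continuous.

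We have $m_i(z)^p\asymp(1\vee e_i)^{p-1}$, and hence $\|(m_i(z)h_i)_i\|\asymp\|h\|_z$. Since $0\le\varphi''(u)\le(1\vee u)^{p-2}$, the partial derivatives of $m_i^p$ with respect to $e_i$ and $e_{i+1}$ are at most
\[\int_0^1(1\vee se_i)^{p-2}\,ds\lesssim(1\vee e_i)^{p-2}.\]
Let $\Delta=\sup_i|e_i-e_i'|$. It follows that $|m_i(z)-m_i(w)|\lesssim\Delta(1\vee e_i)^{-1/p}$. By \eqref{EqLog},
\[\big\|\Omega z-\Omega w-(m_i(z)(z_i-w_i))_i\big\|\lesssim L(z)\Delta.\]
Now $\Delta\lesssim L(z)\|z-w\|_z$ by \eqref{EqEnergy}, which gives the upper bound in \eqref{EqOmega} and the continuity of $\Omega$. Also, $\varphi^{1/p}$ has derivative at least $1/p$. So $\Delta\le p\sup_i|\tau_i(\Omega z)-\tau_i(\Omega w)|\le p\|\Omega z-\Omega w\|$, which gives the lower bound.
\end{proof}

\subsection{Approximate translations}
The following is the key technical step. Most of its constants are exponential in $k$. The point is that the constant in (2), which is the only one that will be iterated, is polynomial.

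\begin{proposition}\label{PropStage}
There is $A\ge1$, depending only on $p$, with the following property. For every $k\ge1$, there are a map $g:\ell_p\to L_p$ with $g(0)=0$, and bijections $T_y:\ell_p\to\ell_p$, for $y\in B_{L_p}$, with $T_0=\Id$, such that, if
\[\varepsilon^+(y,z)=y-g(T_yz)+g(z)\ \text{ and }\ \varepsilon^-(y,z)=y-g(z)+g(T_y^{-1}z),\]
then:
\begin{enumerate}
\item $\|\varepsilon^\pm(y,z)\|\lesssim2^{-k}$ for all $y$ and $z$.
\item $\|\varepsilon^\pm(y,z)-\varepsilon^\pm(x,z)\|\lesssim k^2\|y-x\|$ for all $x$, $y$ and $z$.
\item For all $\rho>0$, the maps $g$ and $(y,z)\mapsto T_y^{\pm1}z$ are $A^k\log^3(e+\rho)$-Lipschitz on the set where $\|z\|\le\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the coefficients.} We use the notation of Proposition \ref{PropDecomp}. For $r\in I_k$ and $y\in B_{L_p}$, let $\alpha_r(y)=(3C_1t_r)^{1/p}a_r(y)$, and let $b_r(y)$ be the radial retraction of $D_ry/(3C_1t_r)$ to the unit ball of $F_r$. Then $b_r(0)=0$, $\|\alpha(y)\|_p\lesssim1$ and $\alpha_r(y)^pb_r(y)=a_r(y)^pD_ry$. By Proposition \ref{PropDecomp},
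\begin{gather}
\Big\|y-\sum_r\alpha_r(y)^pb_r(y)\Big\|\lesssim2^{-k},\label{EqD1}\\
\|\alpha(y)-\alpha(x)\|_p+\sup_r\|b_r(y)-b_r(x)\|\lesssim k2^k\|y-x\|,\label{EqD2}\\
\sum_r\Big(|\alpha_r(y)^p-\alpha_r(x)^p|+\|\alpha_r(y)^pb_r(y)-\alpha_r(x)^pb_r(x)\|\Big)\lesssim k^2\|y-x\|.\label{EqD3}
\end{gather}
For \eqref{EqD3}, recall that $u\mapsto(u_n^p)_n$ is Lipschitz from the positive unit sphere of $\ell_p$ into $\ell_1$. Hence $\sum_rt_r|a_r(y)^p-a_r(x)^p|\lesssim kN(x,y)$, and we apply Proposition \ref{PropDecomp}(5) with $e=p$.

\emph{Step 2: the bijections.} Let $V=(\bigoplus_{r\in I_k}F_r)_{\ell_p}$, and identify $\ell_p$ with $Z=\ell_p(V)$. Let $\kappa=2^{-k}$, and let $\eta>0$ be a number to be chosen. Given $y\in B_{L_p}$ and a nonnegative unit vector $\theta\in\ell_p$, define $U_{\theta,y}:Z\to Z$ by
\[(U_{\theta,y}z)_{i,r}=\Pi\big(\eta^{1/p}\theta_i\alpha_r(y),\,b_r(y);\,z_{i,r}\big).\]
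It is inverted by changing the sign of each $b_r(y)$, and $U_{\theta,0}=\Id$. By Lemma \ref{LemPush}(2) and \eqref{EqD2}, there is $M\geq 2$, independent of $\eta$ and with $\log M\lesssim k$, such that
\begin{equation}\label{EqU}
\|U^{\pm1}_{\theta,y}z-U^{\pm1}_{\theta',x}w\|\le M\big(\|z-w\|+\eta^{1/p}\|\theta-\theta'\|+\eta^{1/p}\|y-x\|\big).
\end{equation}

For $z\in Z$ and $i\ge1$, let $\theta_i(z)=w^1_{i-1}((\|z_l\|)_l)$, as in Lemma \ref{LemWindow}. Then $\theta_i(z)=0$ unless $\tau_i(z)<1/2$, and $z\mapsto\theta(z)$ is $K$-Lipschitz for some $K\ge1$ depending only on $p$. Choose $\eta=(4KM)^{-p}$, and put
\[U_yz=U_{\theta(z),y}z.\]
For each $z'$, the map $z\mapsto U^{-1}_{\theta(z),y}z'$ is $1/4$-Lipschitz. So it has a unique fixed point, and $U_y$ is a bijection. If $z'=U_yz$ and $w'=U_xw$, then \eqref{EqU} gives $\|z'-z\|\le1/4$ and
\begin{equation}\label{EqU2}
\|z'-w'\|\le2M\|z-w\|+\|y-x\|,\qquad\|z-w\|\le2M\|z'-w'\|+\|y-x\|/K.
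\end{equation}

\emph{Step 3: the errors.} Define $q:Z\to L_p$ by $q(z)=\sum_{i,r}\lambda_0(z_{i,r})$. By Lemma \ref{LemPush}(1) and \eqref{EqD1},
\begin{equation}\label{EqErr}
\|q(U_yz)-q(z)-\eta y\|\lesssim\eta2^{-k}.
\end{equation}
By Lemma \ref{LemPush}(3) and \eqref{EqD3}, for all $z\in Z$,
\[\|q(U^{\pm1}_{\theta,y}z)-q(U^{\pm1}_{\theta',x}z)\|\lesssim\eta\big(\|\theta-\theta'\|+k^2\|y-x\|\big).\]
We have $U_y^{-1}z=U^{-1}_{\theta,y}z$ with $\theta=\theta(U_y^{-1}z)$. By \eqref{EqU2}, this $\theta$ is a $1$-Lipschitz function of $y$. Therefore
\begin{equation}\label{EqErr2}
\|q(U_y^{\pm1}z)-q(U_x^{\pm1}z)\|\lesssim\eta k^2\|y-x\|.
\end{equation}
With $\Omega$ as in Lemma \ref{LemRescale}, put
\[T_y=\Omega\circ U_y\circ\Omega^{-1}\ \text{ and }\ g=\eta^{-1}q\circ\Omega^{-1}.\]
Items (1) and (2) follow from \eqref{EqErr} and \eqref{EqErr2}.

\emph{Step 4: the Lipschitz constants.} Let $\|z-w\|\le1/2$, $z'=U_yz$ and $w'=U_xw$. If $\tau_i(z)>1$, then $\theta_i(z)=\theta_i(w)=0$. So $(z'-w')-(z-w)$ is supported on coordinates where the weight in $\|\cdot\|_z$ equals $1$, and
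\[\big|\|z'-w'\|_z-\|z-w\|_z\big|\le\|z'-w'\|+\|z-w\|.\]
Together with \eqref{EqU2} and $\|z'-z\|\le1/4$, this gives
\[\|z'-w'\|_{z'}\lesssim M(\|z-w\|_z+\|y-x\|)\ \text{ and }\ \|z-w\|_z\lesssim M(\|z'-w'\|_{z'}+\|y-x\|).\]
Also, \eqref{EqLam}, H\"older's inequality and \eqref{EqEnergy} give $\|q(z)-q(w)\|\lesssim L(z)\|z-w\|_z$.

We combine these estimates with \eqref{EqOmega}. At every point with $\|z\|\le\rho$, the maps $(y,z)\mapsto T_y^{\pm1}z$ have pointwise Lipschitz constant $\lesssim M\log^3(e+\rho)$, and $g$ has pointwise Lipschitz constant $\lesssim\eta^{-1}\log^2(e+\rho)$. Since balls are convex and $\log M+\log\eta^{-1}\lesssim k$, item (3) follows.
\end{proof}

\subsection{From approximate to exact translations}\label{SubChain}
The error left by one approximate translation is now handed to the next, which acts on a new copy of $\ell_p$.

\begin{proof}[Proof of Theorem \ref{ThmTranslate} for $1<p<2$]
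Choose $k_0$ so that, for all $j\geq 1$, the maps $g^{(j)}$ and $T^{(j)}$ given by Proposition \ref{PropStage} with $k=j+k_0$ have errors at most $2^{-j}$. Let $t_j=2^{-j(j-1)/2}$ and $s_j=(4A)^jt_j$. For $\|y\|\le t_j$, define
\[g_j(z)=t_j\,g^{(j)}(z/s_j)\ \text{ and }\ T^j_yz=s_j\,T^{(j)}_{y/t_j}(z/s_j),\]
and let $\varepsilon_j^\pm$ be the corresponding errors. Then $\|\varepsilon_j^\pm\|\le2^{-j}t_j=t_{j+1}$, and $\varepsilon_j^\pm$ has Lipschitz constant $\lesssim j^2$ in $y$.

Below, $C_\rho$ denotes constants which depend only on $p$ and $\rho$. We have $\log(e+\rho/s_j)\le C_\rho j^2$. So, by Proposition \ref{PropStage}(3), there is $B$, depending only on $p$, such that on the set where $\|z\|\le\rho$:
\begin{enumerate}
\item[(a)] $g_j$ is $C_\rho2^{-j}$-Lipschitz;
\item[(b)] the maps $(y,z)\mapsto(T_y^j)^{\pm1}z$ are $C_\rho B^j$-Lipschitz;
\item[(c)] $\|(T_y^j)^{\pm1}z-z\|\le C_\rho B^jt_j$.
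\end{enumerate}
Here (c) follows from (b) and $T_0^j=\Id$. Since $\sup_jB^jt_j<\infty$, it follows that $\varepsilon_j^\pm$ is $C_\rho B^j$-Lipschitz in $z$ on the same set.

Identify $\ell_p$ with $\ell_p(\ell_p)$, and put $g(z)=\sum_jg_j(z_j)$. By (a), this map is well defined and Lipschitz on bounded sets. Given $y\in B_{L_p}$ and $z=(z_j)_j$, define recursively
\[y_1=y,\qquad z_j'=T^j_{y_j}z_j,\qquad y_{j+1}=\varepsilon_j^+(y_j,z_j).\]
This makes sense because $\|y_j\|\le t_j$. By (c), $\Psi_yz=(z_j')_j$ belongs to $\ell_p(\ell_p)$. Clearly $\Psi_0=\Id$. Moreover,
\[g(\Psi_yz)-g(z)=\sum_j(y_j-y_{j+1})=y.\]
The map $\Psi_y$ is a bijection, since it is inverted by the recursion
\[y_1=y,\qquad z_j=(T^j_{y_j})^{-1}z_j',\qquad y_{j+1}=\varepsilon_j^-(y_j,z_j').\]

The two recursions satisfy the same estimates, so we only examine the first. Let $(y,z)$ and $(x,w)$ be at distance $\delta\in(0,1/2]$, with $\|z\|,\|w\|\le\rho$, and let $(x_j)_j$ and $(w_j')_j$ be the sequences produced by $(x,w)$. For some $C$ depending only on $p$,
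\[\|y_{j+1}-x_{j+1}\|\le Cj^2\|y_j-x_j\|+C_\rho B^j\delta.\]
By induction and (b), there is $C'$ depending only on $p$ such that $\|z_j'-w_j'\|\le C_\rho(j+1)^{C'j}\delta$. We use this for $j\le J$, and (c) for $j>J$. Since $\sum_{j>J}B^jt_j\lesssim2^{-J^2/3}$,
\[\|\Psi_yz-\Psi_xw\|\le C_\rho\big(J(J+1)^{C'J}\delta+2^{-J^2/3}\big).\]
Take $J=\lceil(3\log_2(1/\delta))^{1/2}\rceil$. Then $J\log(J+1)=o(\log(1/\delta))$, so the right hand side is $O(\delta^\alpha)$ for every $\alpha<1$. By (c), $\Psi$ is also bounded on bounded sets, which takes care of $\delta>1/2$.
\end{proof}

\subsection{Applications}\label{SubAppl}

\begin{proof}[Proof of Corollary \ref{CorComplemented}]
Let $p<2$ and suppose that $X$ is not isomorphic to $\ell_2$. Then $X$ contains a complemented copy of $\ell_p$ (see \cite{KP} and \cite{AK}), so it is isomorphic to $X\oplus\ell_p$. Since $L_p$ is isomorphic to $\ell_p(L_p)$, Pe\l czy\'nski's decomposition method shows that $X\oplus L_p$ is isomorphic to $L_p$. By Theorem \ref{ThmMain},
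\[X\approx X\oplus\ell_p\approx X\oplus L_p\approx L_p\approx\ell_p.\]
If $p>2$ and $X\approx\ell_p$, then $X$ contains no copy of $\ell_2$, by Proposition \ref{PropLarge}. An infinite dimensional complemented subspace of $L_p$ with no copy of $\ell_2$ is isomorphic to $\ell_p$ \cite{JO}.
\end{proof}

For the last corollary we use stable random variables as M. Mendel and A. Naor do in \cite{MN}, and then sum over scales as in \cite{Assouad}.

\begin{proof}[Proof of Corollary \ref{CorSnow}]
There is a linear map $x\mapsto\xi_x$ from $L_p$ to the random variables on $[0,1]$ such that $\E e^{i\xi_x}=e^{-\|x\|^p}$. Let $u(x)=e^{i\xi_x}$. It belongs to the unit sphere of complex $L_p$, which as a real space is isomorphic to $L_p$. Let $h=x-y$. We have
\[\|u(x)-u(y)\|\ge|\E(e^{i\xi_h}-1)|=1-e^{-\|h\|^p}.\]
For every $\beta\in(0,1)$, we also have $\|u(x)-u(y)\|^p\le2^p\,\E|\xi_h|^{\beta p}=C_\beta\|h\|^{\beta p}$.

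Fix $\beta\in(\theta,1)$. Composing $u$ with the equivalence of Theorem \ref{ThmMain}, we get $\phi:L_p\to\ell_p$ and $c,C>0$ such that
\[\|\phi(x)-\phi(y)\|\le C\min\{1,\|x-y\|^\beta\}\ \text{ for all }x,y,\]
and $\|\phi(x)-\phi(y)\|\ge c$ whenever $\|x-y\|\ge1$. Define
\[f(x)=\big(2^{\theta m}(\phi(2^{-m}x)-\phi(0))\big)_{m\in\Z}\in\ell_p(\ell_p).\]
Summing two geometric series shows that $\|f(x)-f(y)\|\le C'\|x-y\|^\theta$. The coordinate $m$ with $2^m\le\|x-y\|<2^{m+1}$ shows that $\|f(x)-f(y)\|\ge c2^{-\theta}\|x-y\|^\theta$.
\end{proof}

Our results do not decide whether $L_p$, $1<p<2$, is determined by its uniform structure (see \cite[Problem 1]{GLZ}), nor whether asymptotically coarse Lipschitz equivalent Banach spaces must be coarse Lipschitz equivalent \cite[Problem 3.2]{BragaLancien}. Also, for $1<p<2$, the modulus obtained in Subsection \ref{SubChain} is much larger than the obstruction in Theorem \ref{ThmDist}. This suggests the following question.

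\begin{problem}
Let $1<p<2$. Is there a bijection $L_p\to\ell_p$ which, together with its inverse, has modulus of continuity $O(t\log^{1/p-1/2}(1/t))$ on bounded sets?
\end{problem}

\end{document}
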